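\documentclass{amsart}
\usepackage{amssymb}
\def\PP{\mathbb P}\def\HH{\mathbb H}\def\QQ{\mathbb Q}
\def\O{\mathcal O}\def\M{\mathcal M}\def\K{\mathcal K}\def\E{\mathcal E}
\def\F{\mathcal F}\def\G{\mathcal G}\def\U{\mathcal U}\def\B{\mathcal B}
\def\C{\mathsf C}\def\n{\mathfrak n}\def\e{\varepsilon}\def\l{\lambda}
\def\W{{\textstyle\bigwedge}}
\def\DR{\operatorname{DR}}\def\Hom{\operatorname{Hom}}\def\GL{\operatorname{GL}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Lemma}{Lemma}
\renewcommand{\theLemma}{A.\arabic{Lemma}}
\numberwithin{equation}{section}

\begin{document}
\title{$N_p$ property for Veronese embeddings of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13D02, 14M12, 05E10}
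\keywords{Syzygies, Veronese varieties, matching complexes, Penrose transform.}

\begin{abstract}
We prove that in characteristic zero the $d$-th Veronese embedding of a projective space of any dimension has property $N_p$ for $p\le\min\{3d-3,\,5(d+1)/2\}$. The best earlier bound for general $d$ was $d+1$. As a consequence, the Ottaviani--Paoletti conjecture, previously known in all dimensions for $d\le 3$, holds for $d\le 11$. The proof uses no computer calculation.
\end{abstract}
\maketitle

\section{Introduction}
We work over a field $k$ of characteristic zero, which may be assumed algebraically closed. Fix $d\ge2$ and a vector space $V$ of dimension $n+1$, and write $S^jV$ for its symmetric powers. The Koszul cohomology group $K^d_{p,q}(V,b)$ is the middle homology of
\begin{align*}
\W^{p+1}S^dV\otimes S^{(q-1)d+b}V&\to\W^pS^dV\otimes S^{qd+b}V\\
&\to\W^{p-1}S^dV\otimes S^{(q+1)d+b}V.
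\end{align*}
The $d$-th Veronese embedding of $\PP(V)$ has property $N_p$ if $K^d_{i,q}(V,0)=0$ for all $i\le p$ and $q\ge2$.

\begin{Conjecture}[Ottaviani--Paoletti \cite{OP}]
The $d$-th Veronese embedding of $\PP(V)$ has property $N_{3d-3}$.
\end{Conjecture}

Property $N_{3d-2}$ fails for $n\ge2$ and $d\ge3$ \cite{OP}, so this would be optimal. The conjecture holds for $n\le2$ \cite{B,OP} and for $d=2$ \cite{JPW}. For $d=3$, Rubei \cite{Ru} obtained $N_4$, and Vu \cite{V} proved the conjecture by a computer-assisted study of matching complexes. For general $d$, Green \cite{G} proved $N_d$, and Bruns, Conca and R\"omer \cite{BCR} proved $N_{d+1}$. To our knowledge the latter has remained the best bound valid in all dimensions; the constants in Park's asymptotic theorem \cite{P} depend on $n$. Our main result is the following.

\medskip\noindent
{\bf Theorem \ref{main}.} The $d$-th Veronese embedding of any projective space has property $N_p$ for
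$$p\le\min\{3d-3,\ 5(d+1)/2\}.$$
In particular, Conjecture 1 is true for $d\le11$.
\medskip

We do not settle the conjecture for $d\ge12$. Remark \ref{gap} identifies the single step at which we lose. On the way we prove a statement about all Veronese modules.

\medskip\noindent
{\bf Theorem \ref{lines}.} If $c=(q-1)d+b\ge d-1$, then $K^d_{p,q}(V,b)=0$ for $p\le 2c$.
\medskip

Here the earlier range was $p\le c+1$ \cite{BCR}. Ein, Erman and Lazarsfeld \cite[Theorem 2.1]{EEL} showed that $K^d_{2d-1,1}(V,d-1)\ne0$ for $n\ge2$ and $d\ge3$. So Theorem \ref{lines} is sharp for $c=d-1$, as they conjectured.

Let $C^d_N$ be the matching complex, whose faces are the families of pairwise disjoint $d$-subsets of an $N$-set. Suppose $N=(p+q)d+b$. By \cite[Theorem 5.3]{KRW}, the Schur functor $S_\l$ has the same multiplicity in $K^d_{p,q}(-,b)$ as the Specht module of $\l$ has in $\tilde H_{p-1}(C^d_N;\QQ)$. The two theorems therefore translate as follows.

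\begin{Corollary}
We have $\tilde H_{p-1}(C^d_N;\QQ)=0$ if $N-(p+1)d\ge\max\{d-1,p/2\}$. The same holds if $N=(p+2)d$ and $p\le\min\{3d-3,5(d+1)/2\}$.
\end{Corollary}

Our proof resolves the exterior powers of the syzygy bundle by Schur functors of $\Omega_{\PP^n}(1)$. It then transfers their cohomology to the Grassmannians of lines and of planes. The transfer, by a relative de Rham complex and the theorems of Bott and Kostant, is the Penrose transform as developed in \cite{BE}. On the plane we also use a filtration by general points, an idea that goes back to Green and Lazarsfeld \cite{GL}.

In the second section we treat lines, obtain Theorem \ref{lines}, and prove the vanishing statements that we need on $\PP^2$. In the third section we pass from planes to $\PP^n$ and deduce the main theorem. The weight calculations are collected in the appendix.

\section{Cohomology of the syzygy bundle}
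Enlarging $V$ only adds direct summands to $K^d_{p,q}(V,b)$, so we assume $n\ge2$. Let $X=\PP(V)$ be the space of rank one quotients of $V$. Let $R$ and $M$ be the kernels of $V\otimes\O\to\O(1)$ and $S^dV\otimes\O\to\O(d)$. As usual,
\begin{equation}\label{kos}
K^d_{p,q}(V,b)=H^1\big(X,\W^{p+1}M((q-1)d+b)\big).
\end{equation}
The Koszul complex of $R\subset V\otimes\O$ gives a resolution $\M$ of $M$, with
$$\M_i=\W^{i+1}R\otimes S^{d-1-i}V\qquad(i\ge0).$$
For a subspace $U\subset S^{d-1}V$ put $\M_U=\M/(R\otimes U)$, so that only the term of degree $0$ changes. We call $U$ \emph{good} if no nonzero element of $U$ vanishes on a line of $X$.

Exterior powers of a complex are the sign-isotypic parts of its tensor powers, and they preserve quasi-isomorphisms. The $i$-th term of $\W^m\M_U$ is a direct sum of bundles $S_\l R$ with $|\l|=m+i$. For a complex $\K$ on $X$, let $\C(\K)$ be the complex with terms $H^2(X,\K_i)$. By Bott's theorem, $H^2(S_\l R(c))\ne0$ forces $\l_2\ge c+3$. Hence
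\begin{equation}\label{size}
\C_i\big(\W^m\M_U(c)\big)=0\quad\text{if } m+i<2c+6 .
\end{equation}

Let $s\in\{1,2\}$ with $s<n$. Let $G$ be the Grassmannian of $s$-planes in $X$, with tautological sequence $0\to A\to V\to Q\to0$, where $Q$ has rank $s+1$. The incidence variety $Y=\PP_G(Q)$ has projections $\rho:Y\to X$ and $\pi:Y\to G$; we usually omit pullbacks. Put $F=\ker(Q\to\O(1))$. On $Y$ we have
$$0\to A\to R\to F\to0,\qquad \Omega^1_{Y/X}=A\otimes F^*.$$
For a bundle or complex $E$ on $X$, let $\DR E=\rho^*E\otimes\Omega^\bullet$ be the relative de Rham complex, where $\Omega^j=\Omega^j_{Y/X}$. For a subquotient complex $\E$ of it, set
$$\Phi(\E)=R\Gamma(G,R^s\pi_*\E),$$
with $R^s\pi_*$ applied term by term, and write $\Phi^r(\E)$ for its cohomology. Thus $H^h(G,R^s\pi_*(\K_i\otimes\Omega^j))$ contributes to $\Phi(\DR\K)$ in degree $j+h-i$.

Sections of $E$ are flat, and $R^s\pi_*$ is the top direct image. So there are morphisms
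\begin{equation}\label{pen}
R\Gamma(X,E)\to R\Gamma(Y,\DR E)\to\Phi(\DR E)[-s],
\end{equation}
functorial in $E$. All the filtrations used below split termwise, locally over $G$, and are therefore compatible with $R^s\pi_*$.

\begin{Proposition}\label{shift}
Let $U$ be good of dimension $a<d$, let $c\ge d-a-1$ and $m\le3c+3$, and put $\K=\W^m\M_U(c)$. Then
$$\HH^r(X,\K)\cong H_{5-r}(\C(\K))\qquad\text{for all } r\ge1.$$
\end{Proposition}
\begin{proof}
Take $s=1$. We first show that $\Phi(\DR\K)$ is acyclic. Replacing $R$ by $A$ gives a subcomplex of $\rho^*\M_U$ that is pulled back from $G$. The quotient is the tensor product of $F$ with
$$\cdots\to\W^2A\otimes S^{d-3}V\to A\otimes S^{d-2}V\to S^{d-1}V/U.$$
As $U$ is good, this complex resolves the bundle $S^{d-1}Q/U$, of rank $d-a$. So $\rho^*\K$ has a filtration whose $v$-th piece is $F^v(c)$ tensored with a complex from $G$, and that complex is exact for $v>d-a$. For $v\le d-a$, the bundle $F^v(c)\otimes\Omega^j$ has fibre degree $c-v+j\ge-1$, so its $R^1\pi_*$ vanishes. Hence $R^1\pi_*(\K\otimes\Omega^j)$ is exact for every $j$, which proves the claim.

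Let $Z(E)$ be the cone of the composite (\ref{pen}), shifted by $-1$. By the claim, there is a spectral sequence
$$E_1^{-i,q}=H^q(Z(\K_i))\ \Longrightarrow\ \HH^{q-i}(X,\K).$$
Consider a summand $E=S_\l R(c)$ of $\K_i$, and let $t$ be as in Lemma \ref{transform}. That lemma gives the following.
\begin{itemize}
\item If $t=0$, then $Z(E)$ has cohomology only in degree $0$.
\item If $t=1$, then $Z(E)$ is acyclic.
\item If $t=2$, then $Z(E)$ has cohomology only in degree $5$, where it is naturally $H^2(X,E)$.
\item If $t\ge3$, then $Z(E)$ has cohomology only in degrees $q\le3t-1$. Since $m+i\ge t(c+t+1)$, we get $q-i\le m-3c-4<0$.
\end{itemize}
So in total degrees $\ge0$ the only rows are $q=0$, which lies in total degrees $\le0$, and $q=5$, which agrees there with $\C(\K)$. The assertion follows.
\end{proof}

\begin{Theorem}\label{lines}
If $c=(q-1)d+b\ge d-1$, then $K^d_{p,q}(V,b)=0$ for $p\le2c$.
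\end{Theorem}
\begin{proof}
By (\ref{kos}) and Proposition \ref{shift} with $U=0$, the group is $H_4(\C(\W^{p+1}\M(c)))$. It vanishes by (\ref{size}).
\end{proof}

For the rest of this section $X$ is a plane, and $B=S^{d-1}V$.

\begin{Proposition}\label{generic}
Let $U\subset B$ have dimension $a$, let $e=d-a\ge4$, and let $m\le3e-2$. Then $\HH^r(X,\W^m\M_U(e))=0$ for $r\ge2$. If $U$ is general, this also holds for $r=1$.
\end{Proposition}
\begin{proof}
The complex $\M_U$ is quasi-isomorphic to $[R\otimes U\to M]$. So $\HH^r=0$ for $r\ge3$, and $\HH^2$ is a quotient of $H^2(\W^mM(e))$. That group is a quotient of $H^1(\W^{m-1}M(e+d))$, which is zero by Theorem \ref{lines}.

For $r=1$, by semicontinuity it is enough to find one suitable $U$. Take a set $\Sigma$ of $\binom d2+e$ general points, and let $U$ consist of the forms vanishing on $\Sigma$. Then $B/U=k^\Sigma$. The space $N=k^\Sigma/S^{d-2}V$ has dimension $e$, and each $x\in\Sigma$ determines a nonzero vector $v_x\in N$.

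Blow up $\Sigma$. Write $H$ for the class of a line, and $E_T$ for the sum of the exceptional curves over a set $T$. Evaluation at $x$ gives
$$0\to\O(-H+E_x)\to R\to\O(-E_x)\to0,$$
and the differential of $\M_U$ lands in the sum of these kernels. Thus $\M_U$ resolves an extension of $\bigoplus_x\O(-E_x)$ by
$$\G=\operatorname{coker}\Big(S^{d-2}V\otimes\O(-H)\to\bigoplus_x\O(-H+E_x)\Big).$$
The bundle $\G$ is obtained from $N\otimes\O(-H)$ by allowing a simple pole along each $E_x$ in the direction $v_x$. It suffices to show that $H^1(\W^j\G(eH-E_T))=0$ for $T\subset\Sigma$ with $j+|T|=m$. Pushing down to $X$ identifies this group with the cokernel of the evaluation map
\begin{equation}\label{eval}
\W^jN\otimes S^{e-j}V\to\bigoplus_{x\in T}\W^j(N/v_x).
\end{equation}

We reduce to the case $a=0$. For fixed $j$ and $T$, surjectivity of (\ref{eval}) is an open condition on the ordered set $\Sigma$, as long as $\dim N=e$ and $v_x\neq0$ for $x\in T$. Since $e\ge4$, we have $|T|\le\binom{e+1}2$. Specialize $\Sigma$ to $\Sigma_0\cup\Sigma'$, where $\Sigma_0\supset T$ consists of $\binom{e+1}2$ general points, and $\Sigma'$ consists of $\binom d2-\binom e2$ general points of a general curve $g=0$ of degree $a$. Then $S^{d-2}V/gS^{e-2}V\cong k^{\Sigma'}$, so $N\cong k^{\Sigma_0}/gS^{e-2}V$. Up to rescaling the $v_x$, the map (\ref{eval}) is now the one for $a=0$, $d=e$ and the set $\Sigma_0$.

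Assume then that $a=0$. Let $W_0$ be the space of forms of degree $e$ vanishing on $\Sigma$. Now $\G$ is the kernel of $W_0\otimes\O\to\O(eH-E_\Sigma)$. Imposing further general points $x_1,\dots,x_{e-1}$, one at a time, gives $W_0\supset\dots\supset W_{e-1}$, where $W_{e-1}$ is a general pencil. Let $\Gamma$ be its set of $e^2$ base points. By the general position theorem \cite[III.1]{ACGH}, any $\binom{e+2}2-2$ points of $\Gamma$ impose independent conditions on forms of degree $e$. In particular, the base scheme of $W_i$ is $\Sigma\cup\{x_1,\dots,x_i\}$ for $i\le e-2$.

Let $\Gamma'=\Gamma\setminus(\Sigma\cup\{x_1,\dots,x_{e-2}\})$, a set of $\binom{e-1}2+1$ points. On the blowup of $\Gamma$, the kernels of the evaluation maps of the $W_i$ filter $\G$ with quotients
$$\O(-E_{x_1}),\ \dots,\ \O(-E_{x_{e-2}}),\quad \O(-E_{\Gamma'}),\quad \O(-eH+E_\Gamma).$$
So $\W^j\G(eH-E_T)$ is filtered by line bundles of two kinds. The first kind is $\O(E_Z)$ with $Z\subset\Gamma$. The second is $\O(eH-E_Z)$ with $Z\subset\Gamma$ and
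$$|Z|\le m+\tbinom{e-1}2\le\tbinom{e+2}2-2.$$
Both kinds have $H^1=0$.
\end{proof}

The next complex describes the directions normal to a plane. For a vector space $A$, put
$$\B(m,o)=\bigoplus_{l+j=o}\W^l(A\otimes B)\otimes\W^{m-l}\M\otimes\W^j(A\otimes R^*)\otimes\O(d).$$
It is a double complex. One differential comes from $\M$. The other is induced by the tautological map $A\otimes B\to\M_0\otimes(A\otimes R^*)$, and it raises $j$ by one. As before, homological degree $i$ in $\W^{m-l}\M$ gives total degree $j-i$.

\begin{Proposition}\label{normal}
If $m\le3d-2$ and $o\le d-4$, then the total complex obtained by applying $H^2(X,-)$ to the terms of $\B(m,o)$ is exact in degree $-4$.
\end{Proposition}
\begin{proof}
Put $\n=\Hom(A,R)$. For fixed $i$, the second differential makes $\B(m,o)$ the part of $A$-degree $o$ of the Lie algebra cochain complex
$$C^\bullet\big(\n,\W^{m-i}((A\oplus R)\otimes B)\big)\otimes S^i(\W^2R\otimes S^{d-2}V)\otimes\O(d).$$
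This is a split complex of completely reducible homogeneous bundles. Let $j\ge1$ and $i=j+4$. By Lemma \ref{stable}, every $S_\alpha R(d)$ in its $j$-th cohomology has $\alpha_2\le o+5<d+3$, and so has no $H^2$. It is therefore enough to prove that $H_4(\C(\mathcal I))=0$, where $\mathcal I$ is the subcomplex of $\n$-invariants.

Fix a partition $\mu$ of $o$, and let $\mathcal I_\mu$ be the $S_\mu A$-isotypic part of $\mathcal I$. Put $a=\mu_1$, $e=d-a$ and $m'=m-o-2a$. Then $e\ge4$ and $m'\le3e-2$. Let $Z$ be the Grassmannian of $a$-dimensional subspaces of $B$. Write $D$ for its dimension and $\U$ for its tautological subbundle. The Cauchy formula and the wedge product give a map of complexes on $Z\times X$,
$$S_\mu A\otimes S_{\mu'}\U\otimes\det(R\otimes\U)\otimes\W^{m'}\M_\U(d)\to\mathcal I_\mu\otimes\O_Z,$$
where $\mu'$ is the conjugate partition. The image is invariant because $\n$ sends $A\otimes\U$ into $R\otimes\U$. The map is injective on fibres.

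Put $\mathcal L=\omega_Z\otimes S_{\mu'}\U\otimes(\det\U)^2$. As bundles on $Z$, the terms of $\W^{m'}\M_\U$ are sums of $S_\nu(B/\U)$ with $\nu_1\le2$. By Serre duality and the Borel--Weil theorem, $\mathcal L\otimes S_\nu(B/\U)$ has cohomology only in degree $D$. There it equals $S_{\kappa'}B$, where $\kappa=(\nu'_1+a,\nu'_2+a,\mu)$.

These are exactly the partitions $\kappa$ that index the $S_\mu A$-isotypic invariants in $\W((A\oplus R)\otimes B)=\bigoplus_\kappa S_\kappa(A\oplus R)\otimes S_{\kappa'}B$. Twist the map above by $\omega_Z$ and apply $H^D(Z,-)$. The result is nonzero on each irreducible $S_{\kappa'}B$, so it is an isomorphism onto $\mathcal I_\mu$. Since $\det R\cong\O(-1)$, we obtain
$$H_4(\C(\mathcal I_\mu))=S_\mu A\otimes\HH^{D-4}(Z,\mathcal L\otimes\mathcal C),$$
where $\mathcal C$ is the complex of bundles on $Z$ with fibres $\C(\W^{m'}\M_U(e))$.

This group is built from subquotients of $H^{D-r}(Z,\mathcal L\otimes\mathcal H_{4-r}(\mathcal C))$ for $r\ge0$. It remains to see that the support of $\mathcal H_{4-r}(\mathcal C)$ has codimension greater than $r$.

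Forms with a linear factor have codimension at least $d-2$ in $\PP(B)$. So the subspaces $U$ that are not good have codimension at least $e-1$ in $Z$. By Propositions \ref{shift} and \ref{generic}, the sheaf $\mathcal H_4(\mathcal C)$ vanishes at a general point, and for $r\ge1$ the sheaf $\mathcal H_{4-r}(\mathcal C)$ vanishes at every good $U$. By (\ref{size}), the latter sheaf is zero unless $r\le m'-2e-2\le e-4$. This gives the required codimension.
\end{proof}

\section{Proof of the main theorem}
In this section $n\ge3$ and $s=2$. We write
$$m=2d+2+\e,\qquad 0\le\e\le d-4,\qquad \K=\W^m\M(d).$$

\begin{Proposition}\label{transfer}
We have $K^d_{m-1,2}(V,0)\cong\Phi^{-4}(\DR\K)$.
\end{Proposition}
\begin{proof}
By (\ref{kos}) and Proposition \ref{shift}, the left side is $H_4(\C(\K))$. Apply Lemma \ref{transform} to a summand $E=S_\l R(d)$ of $\K_i$. If $t\le2$, then $\Phi(\DR E)$ is $H^2(X,E)$, placed in degree $0$. If $t\ge3$, its cohomology lies in degrees $q\le5(t-2)$, and
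\begin{equation}\label{far}
q-i\le5(t-2)+m-t(d+t+1)\le m-3d-7\le-9.
\end{equation}
These summands do not affect degree $-4$.
\end{proof}

Let $\M^A\subset\rho^*\M$ be the subcomplex obtained by replacing $R$ with $A$. Let $\K^{(l)}\subset\rho^*\K$ be generated by the products with at least $l$ factors in $\M^A$. The connection maps $\K^{(l)}$ into $\K^{(l-1)}\otimes\Omega^1$. Hence
$$\F^o=\bigoplus_j\K^{(o-j)}\otimes\Omega^j$$
defines a finite decreasing filtration of $\F^0=\DR\K$ by subcomplexes.

\begin{Proposition}\label{deep}
We have $\Phi^{-4}(\F^{\e+1})=0$.
\end{Proposition}
\begin{proof}
Filter $\F^{\e+1}$ first by the homological degree $i$, and then by $A$-degree as in the appendix. For each $i$ we obtain a subcomplex $\mathcal A_i$ of the cochain complex $C^\bullet(\n,\operatorname{gr}\K_i)$, where $\n=\Hom(A,F)$. It is a split complex of completely reducible homogeneous bundles.

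Suppose that a summand $S_\alpha F\otimes S_\mu A(d)$ of $\mathcal H^j(\mathcal A_i)$ contributes to degree $-4$. Then $\alpha_2\ge d+3$ and
$$H^h(G,S_\beta Q\otimes S_\mu A)\ne0,\qquad \beta=(\alpha_1-1,\alpha_2-1,d+2),\qquad h=i-j-4.$$
Since $|\alpha|+|\mu|=m+i$, we have $|\mu|-j\le\e+h$.

The bundle $S_\mu A$ occurs in $A^{\otimes(|\mu|-j)}\otimes\W^j(A\otimes F^*)$, and the second factor supplies at most two boxes to each row. So $\mu_1+\dots+\mu_u\le\e+h+2u$ for all $u$. If $h>0$, then Lemma \ref{bott} gives $u(d+1)\le\e$ for some $u\ge1$, which is impossible. Thus $h=0$, $i=j+4$ and $|\mu|\le\e+j$. There are three cases.

If $j=0$, then $|\mu|\le\e$. But every term of $\mathcal A_i$ has $A$-degree at least $\e+1$.

If $j\ge\e+2$, then $\mathcal A_i$ equals the full cochain complex in degrees $\ge j-1$. Our summand is then one of those listed in the proof of Lemma \ref{transform}. As $j>0$, it has $t\ge3$, which contradicts (\ref{far}).

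Finally, let $1\le j\le\e+1$. The complex $\W^m\M$ is a direct summand of $\M^{\otimes m}$, compatibly with the filtrations. The $i$-th term of $\M^{\otimes m}$ is a sum of bundles $R^{\otimes m'}\otimes L$, where $L$ is a tensor product of at most $i$ bundles $\W^vR$ with $v\ge2$. Filter further by the $A$-degree of $L$, so that $\n$ acts trivially on $L$ in the graded complex.

The graded differential preserves the $A$-degree of $C^\bullet(\n,(A\oplus F)^{\otimes m'})$. So the part that comes from $\F^{\e+1}$ is a direct summand of
$$C^\bullet(\n,(A\oplus F)^{\otimes m'})\otimes\operatorname{gr}L.$$
By Lemma \ref{stable}, the relevant $F$-weights in the $j$-th cohomology of the first factor have second entry at most $\e+1-j$. By Pieri's rule, $L$ raises that entry by at most $i$. Hence $\alpha_2\le\e+5<d+3$, a contradiction.
\end{proof}

\begin{Proposition}\label{graded}
If $2\e\le d+3$ and $0\le o\le\e$, then $\Phi^{-4}(\F^o/\F^{o+1})=0$.
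\end{Proposition}
\begin{proof}
The complex in question is $\O_Y$-linear, with terms
$$\W^l\M^A\otimes\W^{m-l}(\M/\M^A)\otimes\Omega^j(d),\qquad l+j=o.$$
Let $I_1\supset I_2$ be the subbundles $A\cdot S^{d-1}V$ and $A^2\cdot S^{d-2}V$ of $S^dV\otimes\O_G$. Then $I_1/I_2=A\otimes S^{d-1}Q$, and $\M^A$ resolves $I_1$. The projections $R\to F$ and $V\to Q$ map $\M/\M^A$ to
$$\M_Q=[\W^2F\otimes S^{d-2}Q\to F\otimes S^{d-1}Q].$$
On the graded piece of $F$-degree $v$, this map is $\W^vF$ tensored with the Koszul resolution of $S^{d-v}Q$ on $G$.

So, without changing $\Phi$, we may replace $\M^A$ by $I_1$ and $\M/\M^A$ by $\M_Q$. The de Rham differential is then induced by
$$I_1\to A\otimes S^{d-1}Q\to(F\otimes S^{d-1}Q)\otimes\Omega^1.$$
This map kills $I_2$. Filtering by the number $l$ of factors in $I_2$, we obtain the graded pieces
$$\W^lI_2\otimes\B(m-l,o-l),\qquad 0\le l\le o,$$
where $\B$ is now formed fibrewise over $G$.

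Let $\mathcal H^r$ denote the cohomology sheaves of $R^2\pi_*\B(m-l,o-l)$. The terms of this complex, and hence the $\mathcal H^r$, are sums of bundles $S_\beta Q\otimes S_\mu A$ with $\beta_3\ge d+2$ and $|\mu|=o-l$. Indeed, $R^2\pi_*$ produces weights with last entry $d+2$, and the remaining factors are polynomial in $Q$. It is enough to show that
\begin{equation}\label{last}
H^h\big(G,\W^lI_2\otimes\mathcal H^{-4-h}\big)=0\qquad\text{for all }h\ge0.
\end{equation}

For $h=0$ this holds because $\mathcal H^{-4}=0$, by Proposition \ref{normal}. For $h>0$ we use the linear resolution of the square of the ideal generated by $A$. It resolves $I_2$ with $i$-th term $S_{(2,1^i)}A\otimes S^{d-2-i}V$. So $\W^lI_2\otimes S_\mu A$ has a resolution whose $i$-th term is a sum of bundles $S_\nu A$ with
$$|\nu|=l+o+i\le2\e+i.$$
By Lemma \ref{bott}, $H^{h+i}(G,S_\beta Q\otimes S_\nu A)\ne0$ would require $|\nu|\ge h+i+d+3$. This is impossible when $2\e\le d+3$.
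\end{proof}

\begin{Theorem}\label{main}
The $d$-th Veronese embedding of any projective space has property $N_p$ for $p\le\min\{3d-3,\ 5(d+1)/2\}$. In particular, Conjecture 1 is true for $d\le11$.
\end{Theorem}
\begin{proof}
We may assume $n\ge3$. We must show that $K^d_{p,q}(V,0)=0$ for $q\ge2$ and all $p$ in the stated range. Theorem \ref{lines} does this if $q\ge3$, and also if $q=2$ and $p\le2d$.

In the remaining case $q=2$ and $p+1=2d+2+\e$, with $0\le\e\le d-4$ and $2\e\le d+3$. Propositions \ref{deep} and \ref{graded} give $\Phi^{-4}(\DR\K)=0$. By Proposition \ref{transfer}, $K^d_{p,2}(V,0)=0$.

Finally, $3d-3\le5(d+1)/2$ exactly when $d\le11$.
\end{proof}

\begin{Remark}\label{gap}\rm
The inequality $2\e\le d+3$ is used only for the cases $h>0$ of (\ref{last}). Every other step is valid in the whole range $p\le3d-3$. A proof for $d\ge12$ along these lines would have to show that these higher cohomology groups cancel in the spectral sequence. We have not been able to do so.
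\end{Remark}

\section*{Appendix}
We recall the two classical theorems that we use, and carry out the three calculations quoted above.

\emph{Bott's theorem} \cite[Chapter 4]{W}. The bundles $S_\l R(c)$ on $X$, $S_\alpha F\otimes S_\mu A(c)$ on $Y$ and $S_\beta Q\otimes S_\mu A$ on $G$ have weights $(c,\l)$, $(c,\alpha,\mu)$ and $(\beta,\mu)$. Subtract $(0,1,\dots,n)$ from the weight. If two entries coincide, there is no cohomology. Otherwise let $h$ be the number of pairs of entries in increasing order. Then the cohomology is concentrated in degree $h$. Its highest weight is obtained by sorting the entries and adding back $(0,1,\dots,n)$. The same rule computes $R\pi_*$. In particular, for $s=2$, the sheaf $R^2\pi_*(S_\alpha F(c))$ is $S_{(\alpha_1-1,\alpha_2-1,c+2)}Q$ if $\alpha_2\ge c+3$, and is zero otherwise.

\emph{Kostant's theorem} \cite{K}. Let $F$ have rank $s$, and let $\n=\Hom(A,F)$ act on $A\oplus F$. For a set of row indices $J=\{j_1<\dots<j_s\}$, put $\ell(J)=\sum_u(j_u-u)$. Then
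$$H^j(\n,S_\l(A\oplus F))=\bigoplus_{\ell(J)=j}S_\alpha F\otimes S_\mu A.$$
Here $\alpha_u=\l_{j_u}-(j_u-u)$. The partition $\mu$ consists of the $\l_v$ with $v\notin J$, each increased by the number of elements of $J$ that exceed $v$.

The two theorems are linked as follows. The subbundle $A\subset R$ filters $S_\l R\otimes\Omega^j$ by the degree in $A$, where $\Omega^j$ counts as degree $j$. The de Rham differential respects this filtration. On the associated graded complex the Leibniz term disappears, and only the second fundamental form $A\to F\otimes\Omega^1$ remains. So that complex is $C^\bullet(\n,S_\l(A\oplus F))$.

\begin{Lemma}\label{transform}
Let $E=S_\l R(c)$ with $c\ge0$, and let $t$ be the number of indices $i$ with $\l_i-i>c$. Then $|\l|\ge t(c+t+1)$, and $E$ has cohomology at most in degree $t$. Moreover:
\begin{enumerate}
\item $\Phi^q(\DR E)=0$ unless $q=t-s+2\ell$ with $0\le\ell\le s(t-s)$. In particular, $\Phi(\DR E)$ is acyclic if $t<s$.
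\item If $t\ge s$, then {\rm(\ref{pen})} induces an isomorphism $H^t(X,E)\cong\Phi^{t-s}(\DR E)$.
\item For $s=1$ there is a map $H^2(X,E)\to\Phi^3(\DR E)$, defined naturally for all vector bundles $E$, which is bijective when $t\le2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The first assertions follow from $\l_t\ge c+t+1$ and Bott's theorem. By Kostant's theorem, the graded complex of $\DR E$ is quasi-isomorphic to a direct sum of bundles $E_J$, placed in degree $\ell(J)$. After the shift in Bott's theorem, the weight of $E_J$ is a rearrangement of that of $E$, with $\ell(J)$ further increasing pairs. So $E_J$ has cohomology at most in degree $t+\ell(J)$, where it is isomorphic to $H^t(X,E)$.

We have $R^s\pi_*E_J\ne0$ exactly when $J\subset\{1,\dots,t\}$, and then the other direct images vanish. Thus $\HH^*(Y,\DR E)$ receives one copy of $H^t(X,E)$ in degree $t+2\ell(J)$ for each $J$. The complex $\Phi(\DR E)[-s]$ receives the copies with $J\subset\{1,\dots,t\}$. Both spectral sequences degenerate by parity, and the map between them is the identity on the common terms. This proves (1).

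The map $H^t(X,E)\to\HH^t(Y,\DR E)$ is split by the projection to $H^t(Y,\rho^*E)$. It is therefore bijective, by dimension, and (2) follows.

For $s=1$ the map $\rho$ is a projective bundle. If $\eta$ is the relative de Rham class of $F$, then $\HH^*(Y,\DR E)=\bigoplus_{\ell<n}H^*(X,E)\,\eta^\ell$. The map in (3) is multiplication by $\eta$, followed by $\HH^4(Y,\DR E)\to\Phi^3(\DR E)$.
\end{proof}

\begin{Lemma}\label{bott}
Let $s=2$, $\beta_3\ge d+2$ and $h>0$. If $H^h(G,S_\beta Q\otimes S_\mu A)\ne0$, then $\mu_1+\dots+\mu_u\ge h+u(d+3)$ for some $u\ge1$.
\end{Lemma}
\begin{proof}
Suppose that $\mu_v-v-2$ exceeds exactly $g_v$ of the numbers $\beta_1$, $\beta_2-1$, $\beta_3-2$. Let $u$ be the last index with $g_u>0$. Then $h=g_1+\dots+g_u$, and $\mu_v\ge\beta_3+g_v+v\ge d+3+g_v$ for $v\le u$.
\end{proof}

\begin{Lemma}\label{stable}
Let $F$ have rank $2$, and let $S_\alpha F\otimes S_\mu A$ occur in $H^j(\n,S_\kappa(A\oplus F))$ for a partition $\kappa$. If $1\le j\le\e+1$ and $|\mu|\le\e+j$, then $\alpha_2\le\e+1-j$.
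\end{Lemma}
\begin{proof}
Write $J=\{r_1+1,r_2+2\}$. Then $r_1\le r_2$, $r_1+r_2=j$ and $r_2\ge1$. With $w=\kappa_{r_2+2}$ we have $\alpha_2+j=w+r_1$, and
$$r_2w\le\sum_{v\notin J}\kappa_v=|\mu|-j\le\e.$$
If $w\ge1$, then $w+r_1\le w+r_2\le r_2w+1\le\e+1$. If $w=0$, then $w+r_1\le j\le\e+1$.
\end{proof}

\end{document}
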